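# Square-Root Pass Lower Bounds for Minimum s–t Cut, Lexicographically-First MIS and Degeneracy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $p$-pass streaming algorithms need $\Omega(n^2/p^2)$ bits of memory to compute the weighted minimum $s$–$t$ cut value, the lexicographically-first maximal independent set (LFMIS), or the degeneracy of an $n$-vertex graph. The best previous bound for each problem was $\widetilde\Omega(n^2/p^3)$. The semi-streaming pass lower bound therefore rises from $\widetilde\Omega(n^{1/3})$ to $\widetilde\Omega(n^{1/2})$. For LFMIS our bound is optimal up to a constant factor for every $p\le\sqrt n$. The main ingredient is a pointer chasing problem in which reducing the number of rounds by a large constant factor requires communicating a constant fraction of the entire input.

## 1. Introduction

A $p$-pass streaming algorithm reads the edges of an $n$-vertex graph $p$ times, in an adversarial order. It is *semi-streaming* if it uses $n\,\mathrm{polylog}\,n$ bits. Algorithms may be randomized, and random bits are free. Logarithms are to base 2.

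We study three decision problems on simple undirected graphs.

- **Cut.** The edges have positive integer weights. Is the minimum $s$–$t$ cut value odd?
- **LFMIS.** Scan the vertices in their given order, and take each vertex that has no previously taken neighbor. Is a specified vertex taken?
- **Core.** Given $\kappa$, is there a nonempty subgraph of minimum degree at least $\kappa$? Equivalently, is the degeneracy at least $\kappa$?

### Previous results

Assadi, Chen and Khanna [1] introduced hidden pointer chasing. They used it to prove $\Omega(n^2/p^5)$ space lower bounds for computing the LFMIS and for computing the minimum $s$–$t$ cut value with weights $n^{O(p)}$. Assadi, Ghosh, Loff, Mittal and Mukhopadhyay [2] improved both bounds to $\widetilde\Omega(n^2/p^3)$ and proved the same bound for cores and degeneracy. To our knowledge these are the best previous bounds; see also the recent account in [3].

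| | Space for $p$ passes | Semi-streaming passes |
|---|---|---|
| [1]: cut, LFMIS | $\Omega(n^2/p^5)$ | $\widetilde\Omega(n^{1/5})$ |
| [2]: cut, LFMIS, degeneracy | $\widetilde\Omega(n^2/p^3)$ | $\widetilde\Omega(n^{1/3})$ |
| This paper: cut, LFMIS, degeneracy | $\Omega(n^2/p^2)$ | $\widetilde\Omega(n^{1/2})$ |

### New results

**Theorem 1.** *Let $n$ be sufficiently large and $1\le p\le n/\log^5 n$. Every $p$-pass streaming algorithm that solves Cut, LFMIS or Core with probability at least $2/3$ uses $\Omega(n^2/p^2)$ bits.*

*For algorithms that output the minimum cut value or the whole LFMIS, the bound holds for every constant positive success probability. The cut instances have weights at most $n^{O(p)}$.*

The cut bound also holds for directed graphs (replace each edge by two opposite arcs) and for the maximum flow value. Every weight in our instances has the form $c\,2^e$ with $c\le 2n$, so a weighted edge can be written in $O(\log n)$ bits. In the excluded range of $p$, the quantity $n^2/p^2$ is only polylogarithmic.

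Theorem 1 follows from a tradeoff between rounds and communication when the edges are divided between two players.

**Theorem 2.** *Let $n$ be sufficiently large and $1\le r\le 2n/\log^5 n$. Every $r$-round protocol that solves Cut, LFMIS or Core with probability at least $2/3$ communicates $\Omega(n^2/r)$ bits.*

*For the minimum cut value or the whole LFMIS, the bound holds for every constant positive success probability. The cut instances have weights at most $n^{O(r)}$.*

For LFMIS, both theorems match simple algorithms.

**Corollary 3.** *The $p$-pass space complexity of LFMIS is $\Theta(n^2/p^2)$ for $1\le p\le\sqrt n$. Its $r$-round communication complexity is $\Theta(n^2/r)$ for $1\le r\le n/\log^5 n$. In particular, its semi-streaming pass complexity is $\widetilde\Theta(\sqrt n)$.*

We do not claim optimality for Cut or Core. As in [1, 2], our cut instances use superpolynomial weights when $p$ is unbounded. For polynomially bounded weights, van den Brand, Song and Weng [3] give an algorithm with $\widetilde O(\sqrt n)$ passes and $\widetilde O(n^{3/2})$ space.

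### Approach and credit

An $n$-vertex graph has room for $k\approx p$ layers of width $m\approx n/p$, each encoding about $m^2$ bits. The argument of [2] shows that saving a round costs about $m^2$ bits in total. Spread over $p$ passes, this gives space $m^2/p$. We construct a problem for which finishing in $k/100$ rounds costs $\Omega(km^2)$ bits, which gives space $\Omega(m^2)$.

In our problem a walk reads one table entry in each layer. It carries a register of $O(\log n)$ addresses and updates it invertibly, as in a Feistel network. One unknown entry then makes many later addresses unpredictable. We show that a round advances the walk by $O(1)$ layers in expectation, apart from progress that can be charged to layers whose tables are mostly revealed. Each such layer costs $\Omega(m^2)$ communication on average.

The analysis uses tools from query-to-communication lifting: the density-restoring partition of Göös, Pitassi and Watson [4], and the Fourier analysis of inner products on dense sources from [5, 6]. Round-preserving lifting appears in [7]. Mao, Yang and Zhang [8] applied density restoration to ordinary pointer chasing. Our graph reductions adapt the P-completeness constructions of Goldschlager, Shaw and Staples [9], Cook [10], and Anderson and Mayr [11], using only $O(m)$ vertices for each layer of $\Theta(m^2)$ wires. We prove all the versions we need.

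## 2. The communication problem

### Protocols

In an $r$-round protocol, Alice and Bob send $r$ messages in alternation. Given the earlier messages, the possible next messages form a prefix-free set. The receiver of the last message produces the output. The cost is the worst-case total length of the messages.

### Parameters

Let $k,a\ge1$ be integers, and put
$$m=2^a,\qquad d=2\lceil\log(km)\rceil,\qquad \ell=ad.$$
Call $(k,m)$ *admissible* if $m\ge32\ell^2$. We assume this throughout Sections 2–5.

An *address* is an element of $\mathbb A=\mathbb F_2^a$. A *word* is an element $w=(w^0,\dots,w^{d-1})$ of $\mathbb A^d=\mathbb F_2^\ell$. A *cell* is a pair $(j,i)\in[k]\times\mathbb A$, and $j$ is its *layer*. A *table* $W$ assigns a word to each cell.

### The walk

Given a table $W$, start with the register $\sigma=0\in\mathbb A^d$. In step $j=1,\dots,k$, set $z_j=\sigma^0$, read $w=W(j,z_j)$, and update
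$$(\sigma^0,\dots,\sigma^{d-1})\ \longmapsto\ (\sigma^1+w^1,\ \dots,\ \sigma^{d-1}+w^{d-1},\ \sigma^0).\tag{1}$$
The *checksum* of $W$ is
$$\sum_{j=1}^k W(j,z_j)^0\ \in\ \mathbb A.$$
The blocks $w^0$ affect the checksum but not the route of the walk.

For every fixed table, the update has two properties.

**(W1)** Each step is a bijection of $\mathbb A^d$. Indeed, the last block of the new register identifies the word that was read, and we can subtract that word.

**(W2)** Let $e\le d$ and $j+e-1\le k$. The addresses $z_j,\dots,z_{j+e-1}$ are a bijective function of the first $e$ blocks of the register $\sigma$ before step $j$. Indeed, for $0\le i<e$,
$$z_{j+i}=\sigma^i+\sum_{u=0}^{i-1}W(j+u,z_{j+u})^{\,i-u},$$
and this system is triangular.

### Sharing the table

Let $B$ be the power of two with $8\ell\le B<16\ell$. Then $B$ divides $m$. Fix vectors $\gamma_1,\dots,\gamma_B\in\mathbb F_2^\ell$ such that
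$$|\{u:\langle\alpha,\gamma_u\rangle=1\}|\ge B/4\qquad\text{for every }\alpha\ne0.\tag{2}$$
Such vectors exist. For a random choice, Hoeffding's inequality and a union bound give failure probability at most $2^\ell e^{-B/8}<1$.

Split $x,y\in\mathbb F_2^m$ into $B$ equal segments $x^{(u)},y^{(u)}$, and define
$$g(x,y)=\sum_{u=1}^B\langle x^{(u)},y^{(u)}\rangle\,\gamma_u\ \in\ \mathbb F_2^\ell.$$

In the problem $\mathrm{Walk}_{k,m}$, Alice holds a *row* $X_c\in\mathbb F_2^m$ for every cell $c$, and Bob holds a row $Y_c\in\mathbb F_2^m$. They want the checksum of the table $W(c)=g(X_c,Y_c)$. Each player holds $km^2$ bits.

**Theorem 4.** *Let $1\le q\le a$ and $r\ge1$. On uniformly random inputs, an $r$-round protocol of cost $C$ outputs the first $q$ bits of the checksum correctly with probability at most*
$$2^{-q}+\frac{9r}{k}+\frac{128\,C}{km^2}.$$

## 3. Proof of Theorem 4

### 3.1 One round against a random table

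For a set $K$ of cells, define the *progress* $P(K)$ to be the largest $j\in\{0,\dots,k\}$ such that $(1,z_1),\dots,(j,z_j)$ all lie in $K$. It is determined by $K$ and the words on $K$.

A layer is *$K$-heavy* if $K$ contains more than $m/2$ of its cells. For $K\subseteq K'$, define
$$\Delta(K,K')=\Big(P(K')-P(K)-4\,\big|\{j:\ P(K)<j\le P(K'),\ j\text{ is }K'\text{-heavy}\}\big|\Big)^+,$$
where $x^+=\max(x,0)$. Note that $0\le\Delta(K,K')\le k$.

**Lemma 5.** *Fix sets $K\subseteq K'$ and the words on $K$. Let all other words be independent and uniform. Then:*

1. *$\mathbb E\,\Delta(K,K')\le6$.*
2. *If $P(K)<k$, the checksum is uniform.*

*Proof.* If $P(K)=k$, then $\Delta=0$ and there is nothing to prove. Otherwise put $f=P(K)+1$. The cell $(f,z_f)$ and the register before step $f$ are determined by the fixed words, and this cell lies outside $K$. Condition on all words except the word $w$ in this cell.

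The block $w^0$ is uniform and does not affect the route. This proves part 2.

For part 1, "heavy" means $K'$-heavy. Let $L\in\{0,\dots,k-f\}$ be maximal such that the cells visited in layers $f+1,\dots,f+L$ all lie in $K'$. Let $h(i)$ be the number of heavy layers among $f+1,\dots,f+i$. Call $i\in[k-f]$ *good* if $h(i)<i/4$. This notion does not depend on $w$. Since $P(K')\in\{f-1,f+L\}$,
$$\Delta(K,K')\le1+(L-4h(L))^+\le1+L\cdot\mathbf 1[L\text{ is good}].\tag{3}$$

By (1), the register after step $f$ has its first $d-1$ blocks uniform and its last block fixed.

Suppose $i<d$ is good. By (W2), the addresses $z_{f+1},\dots,z_{f+i}$ are independent and uniform. More than $3i/4$ of their layers are not heavy. Hence
$$\Pr[L\ge i]\le2^{-3i/4}.$$

If there is a good $i\ge d$, let $i^*$ be the least one. The layers $f+1,\dots,f+i^*$ contain $\lfloor i^*/d\rfloor\ge i^*/(2d)$ disjoint windows of $d$ consecutive layers. Since $h(i^*)<i^*/4$, one of these windows has fewer than $d/2$ heavy layers.

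If the register after step $f$ were uniform on all of $\mathbb A^d$, then by (W1) and (W2) the addresses in this window would be independent and uniform. The visited cells in the window would all lie in $K'$ with probability at most $2^{-d/2}$. The actual register is uniform on a $1/m$ fraction of $\mathbb A^d$. Therefore
$$\Pr[L\ge i^*]\le m\,2^{-d/2}\le1/k.$$

Substituting both estimates into (3) and using $L\le k$ gives
$$\mathbb E\,\Delta(K,K')\le1+\sum_{i\ge1}i\,2^{-3i/4}+k\cdot\frac1k<6.\qquad\square$$

### 3.2 Dense inputs

A random input $X$ is *dense* on a set $J$ of cells if, for every $I\subseteq J$ and every value $\xi$,
$$\Pr[X_I=\xi]\le2^{-\frac{15}{16}m|I|}.$$
A set of inputs is dense on $J$ if its uniform distribution is. Density on $J$ implies density on every subset of $J$.

The next lemma says that the words on dense cells look jointly uniform, even to a player who knows her whole input. The argument follows [5, 6].

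**Lemma 6.** *Let $X$ and $Y$ be independent and dense on $J$. For a value $x$ of $X$, let $\nu_x$ be the law of $(g(x_c,Y_c))_{c\in J}$, and let $\delta(x)$ be its total variation distance from uniform. Then $\mathbb E\,\delta(X)\le1/k$.*

*Proof.* Let $\alpha=(\alpha_c)_{c\in J}$ be a nonzero tuple of vectors in $\mathbb F_2^\ell$. Put $I=\{c:\alpha_c\ne0\}$. By (2), there is a set $T\subseteq I\times[m]$ of bit positions with $|T|\ge m|I|/4$ such that, for all $x,y$,
$$\sum_{c\in J}\langle\alpha_c,g(x_c,y_c)\rangle=\langle x_T,y_T\rangle.$$
By density, each value of $X_T$, and each value of $Y_T$, has probability at most
$$\mu:=2^{m|I|-|T|}\cdot2^{-\frac{15}{16}m|I|}=2^{-|T|+m|I|/16}.$$

Let $\beta(\xi)=\mathbb E(-1)^{\langle\xi,Y_T\rangle}$. The Fourier coefficient $\widehat{\nu_x}(\alpha)=\mathbb E_{w\sim\nu_x}(-1)^{\langle\alpha,w\rangle}$ equals $\beta(x_T)$. By Parseval's identity,
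$$\mathbb E\,\beta(X_T)^2\le\mu\sum_\xi\beta(\xi)^2=\mu\,2^{|T|}\sum_\zeta\Pr[Y_T=\zeta]^2\le\mu^2\,2^{|T|}\le2^{-m|I|/8}.$$
Hence $\mathbb E|\widehat{\nu_X}(\alpha)|\le2^{-m|I|/16}$.

Fourier inversion gives $\delta(x)\le\frac12\sum_{\alpha\ne0}|\widehat{\nu_x}(\alpha)|$. With $\eta=km\,2^{\ell-m/16}$, we obtain
$$\mathbb E\,\delta(X)\le\tfrac12\big((1+2^{\ell-m/16})^{km}-1\big)\le\tfrac12(e^\eta-1).$$
Since $m\ge32\ell$ and $2^\ell\ge2^d\ge(km)^2$, we have $\eta\le1/k\le 1$. The last expression is therefore at most $\eta\le1/k$. $\square$

We also need the density-restoring partition of [4].

**Lemma 7.** *Let $\mathcal X$ be a nonempty set of inputs and $J$ a set of cells. There are a partition $\mathcal X=\bigsqcup_i\mathcal X^i$ and sets $I_i\subseteq J$ such that the rows in $I_i$ are constant on $\mathcal X^i$, and $\mathcal X^i$ is dense on $J\setminus I_i$. Moreover, if $i$ is the index of the part containing a uniform element of $\mathcal X$, then*
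$$\mathbb E\log\frac{|\mathcal X|}{|\mathcal X^i|}\le\frac{15}{16}m\,\mathbb E|I_i|+2.$$

*Proof.* Construct the parts in order. Let $\mathcal Z_i$ be the set of inputs not yet assigned. Choose an inclusion-maximal $I_i\subseteq J$ such that some value on $I_i$ is taken by at least a $2^{-\frac{15}{16}m|I_i|}$ fraction of $\mathcal Z_i$. The empty set qualifies, so a choice exists. Let $\mathcal X^i$ consist of the elements of $\mathcal Z_i$ with that value.

If $\mathcal X^i$ violated density on some $I'\subseteq J\setminus I_i$, then $I'$ would be nonempty and $I_i\cup I'$ would also qualify. This contradicts maximality.

Put $\rho_i=|\mathcal Z_i|/|\mathcal X|$. Then
$$\log(|\mathcal X|/|\mathcal X^i|)\le\tfrac{15}{16}m|I_i|+\log(1/\rho_i).$$
Part $i$ has probability $\rho_i-\rho_{i+1}$, and
$$\sum_i(\rho_i-\rho_{i+1})\log(1/\rho_i)\le\int_0^1\log(1/u)\,du<2.\qquad\square$$

### 3.3 Refining a protocol

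By averaging, we may assume that the protocol is deterministic. For $\tau=0,\dots,r$, we construct successively finer partitions of the input space into rectangles. Each rectangle is labeled with a set of cells. Write $\mathcal X_\tau\times\mathcal Y_\tau$ for the rectangle containing the random input $(X,Y)$, and $K_\tau$ for its label. Conditioned on this rectangle, $X$ and $Y$ are independent and uniform on its sides.

We maintain three invariants.

- **(I1)** The first $\tau$ messages are constant on the rectangle.
- **(I2)** Both sides are dense on the complement of $K_\tau$.
- **(I3)** The rows in $K_\tau$ of the sender of message $\tau$ are constant on the rectangle.

Start with the whole input space and $K_{-1}=K_0=\varnothing$. Suppose Alice sends message $\tau$, which we call $M_\tau$. The other case is symmetric.

1. Partition $\mathcal X_{\tau-1}$ according to $M_\tau$ and Alice's rows in $K_{\tau-1}\setminus K_{\tau-2}$. Her rows in $K_{\tau-2}$ are already constant, by (I3) at time $\tau-2$.
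2. Partition each resulting set by Lemma 7, with $J$ the complement of $K_{\tau-1}$.
3. Let $\mathcal X_\tau$ be the part containing $X$, and let $I$ be its associated set of cells. Put $K_\tau=K_{\tau-1}\cup I$ and $\mathcal Y_\tau=\mathcal Y_{\tau-1}$.

This preserves all three invariants. In particular, Bob's side remains dense because the complement of the label only shrinks.

**Lemma 8.** $\mathbb E|K_r|\le16(C+2r)/m$.

*Proof.* Let $\mathcal S_\tau$ be the side of the time-$\tau$ rectangle belonging to the sender of message $\tau$. Define
$$D_\tau=m(km-|K_\tau|)-\log|\mathcal S_\tau|.$$
By (I3), $D_\tau\ge0$. Let $\mathcal S_{-1}$ and $\mathcal S_0$ be the players' full input spaces, so that $D_{-1}=D_0=0$.

At time $\tau$, the sender's side shrinks from $\mathcal S_{\tau-2}$ to $\mathcal S_\tau$. In step 1, the expected drop in its log-size is the entropy of the values used to partition it, conditioned on the current rectangle. This is at most
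$$\mathbb E|M_\tau|+m\,\mathbb E|K_{\tau-1}\setminus K_{\tau-2}|.$$
By Lemma 7, the expected drop in step 2 is at most $\frac{15}{16}m\,\mathbb E|K_\tau\setminus K_{\tau-1}|+2$. Meanwhile, the first term of $D$ drops by $m|K_\tau\setminus K_{\tau-2}|$. Thus
$$\mathbb E[D_\tau-D_{\tau-2}]\le\mathbb E|M_\tau|+2-\frac m{16}\,\mathbb E|K_\tau\setminus K_{\tau-1}|.$$
Summing over $\tau$ gives
$$0\le\mathbb E[D_r+D_{r-1}]\le C+2r-\frac m{16}\,\mathbb E|K_r|.\qquad\square$$

**Lemma 9.** *For each $\tau\in[r]$, $\mathbb E\,\Delta(K_{\tau-1},K_\tau)\le7$.*

*Proof.* Suppose Alice sends message $\tau$. Condition on the rectangle at time $\tau-1$ and on her whole input $X=x$. This fixes both $K_{\tau-1}$ and $K_\tau$. By (I3), Bob's rows in $K_{\tau-1}$ are constant, so the words on $K_{\tau-1}$ are fixed as well.

Bob's input is still uniform on $\mathcal Y_{\tau-1}$. Hence the remaining words have the law $\nu_x$ of Lemma 6, with $J$ the complement of $K_{\tau-1}$. If this law were uniform, Lemma 5 would bound the conditional expectation of $\Delta$ by 6. Since $0\le\Delta\le k$, the true conditional expectation is at most $6+k\,\delta(x)$.

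Now average over $x\in\mathcal X_{\tau-1}$. By (I2), Lemma 6 applies and bounds the average by 7. $\square$

### 3.4 Completing the proof

The intervals $(P(K_{\tau-1}),P(K_\tau)]$ are disjoint, and every $K_\tau$-heavy layer is also $K_r$-heavy. There are at most $2|K_r|/m$ layers that are $K_r$-heavy. Since $P(K_0)=0$,
$$P(K_r)\le\sum_{\tau=1}^r\Delta(K_{\tau-1},K_\tau)+\frac{8|K_r|}{m}.$$
Lemmas 8 and 9, together with $m\ge16$, give
$$\mathbb E\,P(K_r)\le7r+\frac{128(C+2r)}{m^2}\le8r+\frac{128\,C}{m^2}.$$
By Markov's inequality,
$$\Pr[P(K_r)=k]\le\frac{8r}{k}+\frac{128\,C}{km^2}.\tag{4}$$

By symmetry, suppose Alice receives the last message. Condition on the final rectangle and on $X=x$. This fixes her output. By (I3), it also fixes the words on $K_r$, and hence $P(K_r)$. If $P(K_r)<k$, part 2 of Lemma 5 shows that her output is correct with probability at most $2^{-q}+\delta(x)$.

Averaging and applying Lemma 6, the success probability is at most
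$$2^{-q}+\frac1k+\Pr[P(K_r)=k].$$
Together with (4), this proves Theorem 4. $\square$

## 4. A circuit with $O(km)$ gates

We use acyclic circuits of AND and OR gates, without parallel wires. The *threshold* $\theta_v$ of a gate is 1 for an OR gate and its fan-in for an AND gate. A gate is true exactly when at least $\theta_v$ of its in-neighbors are true. Gates of fan-in zero provide the constants. The players' inputs determine the wiring.

**Lemma 10.** *There is a circuit $\Gamma(X,Y)$ with $O(km)$ gates in which distinct gates $o_1,\dots,o_a$ compute the bits of the checksum. The gates, their types and thresholds, and a topological order do not depend on $(X,Y)$. Moreover:*

- **(C1)** *The wires entering any one gate depend only on $X$ or only on $Y$. The fan-out of each gate is independent of the input.*
- **(C2)** *Let $\Gamma^*$ contain every wire that occurs for some input. It has $m^{O(k)}$ directed paths, each with $O(k\log m)$ gates.*
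- **(C3)** *The wires consist of $O(km)$ input-independent "ordinary" wires and a set of "bulk" wires. For every input and every false gate $v$,*
$$\#\{\text{true in-neighbors of }v\}+\#\{\text{true out-neighbors of }v\text{ along bulk wires}\}<\theta_v.$$

*Proof.* Represent each bit by two gates, one asserting that it is 0 and one asserting that it is 1. In this representation, a copy, AND or XOR costs $O(1)$ gates of fan-in at most two.

Initialize the register and the running checksum with constants. For layer $j$, let $z$ be the current address and build four stages.

1. **Encode the address.** Compute $\langle u,z\rangle$ for all $u\in\mathbb A$. For $u\ne0$, this takes one XOR of a bit of $z$ with the value for a vector of smaller Hamming weight. Make five copies of each result. This stage has $O(m)$ gates and depth $O(\log m)$.

2. **Select a cell.** For each $i\in\mathbb A$, add an AND gate $e_i$, called a *selector*. For every $u$, it receives wires from the five copy gates asserting that $\langle u,z\rangle$ has the value $\langle u,i\rangle$. Its threshold is $5m$. It has $5m$ true in-neighbors if $i=z$, and exactly $5m/2$ otherwise.

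3. **Read the rows.** For each position $b\in[m]$ and value $\epsilon\in\{0,1\}$, add an OR gate with a wire from every $e_i$ such that $X_{(j,i)}[b]=\epsilon$. Add $2m$ analogous gates for $Y$. These *read gates* represent $X_{(j,z)}$ and $Y_{(j,z)}$. Every selector has exactly $2m$ outgoing wires.

4. **Update.** Compute $g(X_{(j,z)},Y_{(j,z)})$ using $m$ ANDs and balanced XOR trees. Then update the register and the checksum. This takes $O(m+B\ell)=O(m)$ gates and depth $O(\log m)$.

Only the wires entering read gates depend on the input, and (C1) follows.

A path in $\Gamma^*$ meets $O(\log m)$ gates in each layer. They all have fan-in at most two, except for at most one selector (fan-in $5m$) and at most one read gate (fan-in $m$). Tracing paths backwards, there are $2^{O(\log m)}\cdot5m\cdot m=m^{O(1)}$ choices per layer. There are also $O(km)$ choices for the endpoint and $O(k\log m)$ for the length. This proves (C2).

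Declare the wires entering selectors and read gates to be bulk, and all other wires to be ordinary. There are $O(km)$ ordinary wires. The inequality in (C3) is immediate for a false gate with no outgoing bulk wire. Two cases remain.

- A false copy gate from stage 1 feeds only selectors. These are AND gates, so they are false.
- For a false selector, the left side is at most $5m/2+2m<5m$. $\square$

## 5. From the circuit to graphs

**Lemma 11.** *There is an absolute constant $c_0$ with the following property. For each of Cut, LFMIS and Core, an input $(X,Y)$ of $\mathrm{Walk}_{k,m}$ can be mapped to a simple graph on a fixed set of at most $c_0km$ vertices, such that:*

- *the edges, with their weights, split into one set depending only on $X$ and one depending only on $Y$;*
- *the answer to the decision problem determines the first bit of the checksum.*

*For the first two problems, the minimum cut value and the whole LFMIS, respectively, determine the entire checksum. The cut weights are at most $m^{O(k)}$.*

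We prove the three cases in turn. Input-independent edges are always given to Alice.

### 5.1 Minimum $s$–$t$ cut

In reverse topological order, let $\lambda_v$ be the least power of two satisfying
$$\lambda_v\ge m+\sum_{v\to w\text{ in }\Gamma^*}\lambda_w.\tag{5}$$
These numbers do not depend on the input, and they are multiples of $m$. Each $\lambda_v$ is at most twice the right side of (5). By induction,
$$\lambda_v\le m\sum_\pi2^{|\pi|},$$
where $\pi$ ranges over the paths of $\Gamma^*$ starting at $v$, and $|\pi|$ is the number of gates on $\pi$. By (C2), $\lambda_v\le m^{O(k)}$.

The graph has vertices $s$ and $t$, and one vertex for each gate. For a gate $v$ of fan-in $f_v$ in $\Gamma(X,Y)$, add the following edges, which we say *belong to $v$*:

- $\{u,v\}$ of weight $\lambda_v$, for each wire $u\to v$;
- $\{s,v\}$ of weight $(f_v+1)\lambda_v$;
- $\{v,t\}$ of weight $2\theta_v\lambda_v$, omitted if $\theta_v=0$.

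For each $i\in[a]$, also add a new vertex $o_i'$, joined to $o_i$ and to $t$ by edges of weight $2^{i-1}$. By (C1), one player can construct all the edges belonging to any given gate.

We claim that in every minimum cut, the gates on the side of $s$ are exactly the true gates. Suppose not, and let $v$ be the first misplaced gate in topological order. Its in-neighbors are placed correctly. Let $h$ of them be true. The edges belonging to $v$ contribute
$$(h+f_v+1)\lambda_v\ \text{ if $v$ is with $t$},\qquad(f_v-h+2\theta_v)\lambda_v\ \text{ if $v$ is with $s$}.$$
The first quantity minus the second is $(2(h-\theta_v)+1)\lambda_v$. This is at least $\lambda_v$ when $v$ is true, and at most $-\lambda_v$ when $v$ is false. So moving $v$ to its correct side saves at least $\lambda_v$ on these edges.

All other edges at $v$ have total weight at most $m/2+\sum_{v\to w}\lambda_w$, which is less than $\lambda_v$ by (5). The move therefore strictly decreases the cut, a contradiction.

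In a minimum cut, the path $o_i,o_i',t$ thus contributes $2^{i-1}$ if $o_i$ is true and 0 otherwise. All other weights are multiples of $m=2^a$. Hence the minimum cut value modulo $m$ has the checksum as its binary expansion, and its parity is $o_1$.

### 5.2 LFMIS

Replace each gate $v$ by two adjacent vertices $v^+$ and $v^-$. Order these pairs topologically.

- If $v$ is an OR gate, put $v^-$ before $v^+$, and join $v^-$ to $u^+$ for each wire $u\to v$.
- If $v$ is an AND gate, put $v^+$ before $v^-$, and join $v^+$ to $u^-$ for each wire $u\to v$.

By induction, the greedy scan takes exactly one vertex of each pair: $v^+$ if $v$ is true, and $v^-$ if $v$ is false. Indeed, for an OR gate it takes $v^-$ exactly when no in-neighbor is true. For an AND gate it takes $v^+$ exactly when no in-neighbor is false. It takes the second vertex of a pair exactly when it does not take the first.

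The LFMIS therefore determines the checksum. The specified vertex is $o_1^+$. The edges split between the players by (C1).

### 5.3 Cores and degeneracy

**An undirected graph with thresholds.** Build a graph $H$ as follows.

- Each gate is a vertex and keeps its threshold. Attach to it a new leaf of threshold 1.
- Each bulk wire becomes an edge.
- Each ordinary wire $u\to v$ becomes a gadget with three new vertices $x,x',y$, of thresholds $1,1,2$, and edges $ux,\ ux',\ xy,\ x'y,\ yv$.

The graph $H$ has $M=O(km)$ vertices, and $\theta_v\le\deg_H(v)$ for every vertex $v$.

Let $T$ consist of the true gates, their leaves, and the gadget vertices of all ordinary wires whose tail is true. This set has two properties.

**(T1)** *$T$ can be ordered so that every $v\in T$ has at least $\theta_v$ earlier neighbors.*

List the true gates topologically. After each gate, list its leaf and then $x,x',y$ for each of its outgoing ordinary wires. Leaves and gadget vertices meet their thresholds. A true gate has one earlier neighbor for each of its true in-neighbors, so it meets its threshold too.

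**(T2)** *Every vertex $v\notin T$ has at most $\theta_v-1$ neighbors in $T$.*

For a false gate, the number of neighbors in $T$ is the left side of the inequality in (C3). The leaf of a false gate has no neighbor in $T$. In a gadget with a false tail, $x$ and $x'$ have no neighbor in $T$, and $y$ has at most one.

**Turning thresholds into degrees.** Put $\kappa=4M$. Extend $H$ to a graph $G$ in three steps.

1. Add a set $Z$ of $\kappa-1$ vertices carrying a $2M$-regular graph. For example, arrange them on a cycle and join vertices at cyclic distance at most $M$.
2. Add a set $R$ of $2M$ vertices, each joined to $o_1$ and to all of $Z$.
3. Join each $v\in V(H)$ to an initial segment of $Z$, so that its total degree is exactly $\kappa-1+\theta_v$.

Step 3 is possible because the required number of edges is
$$\kappa-1+\theta_v-\deg_H(v)-2M\cdot\mathbf 1[v=o_1],$$
which lies between 0 and $|Z|$. By (C1), $\deg_H(v)$ depends on only one player's input, and that player adds these edges. The graph $G$ has fewer than $7M$ vertices.

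Suppose $o_1$ is false. In $G-T$, every remaining vertex of $H$ has degree at least $\kappa$, by (T2). Every vertex of $R$ has degree $\kappa$. Every vertex of $Z$ has degree at least $2M+2M=\kappa$. So the degeneracy is at least $\kappa$.

Suppose $o_1$ is true, and let $U$ be a set in which every vertex has at least $\kappa$ neighbors in $U$. By induction along the order in (T1), no vertex of $T$ lies in $U$, since it would have at most $\kappa-1$ neighbors there. In particular $o_1\notin U$, so no vertex of $R$ lies in $U$. A vertex of $Z$ then has at most $2M+M<\kappa$ neighbors in $U$, so $U\subseteq V(H)$. Since $M<\kappa$, the set $U$ is empty. So the degeneracy is less than $\kappa$.

This completes the proof of Lemma 11. $\square$

## 6. Proofs of the main results

**Proof of Theorem 2.** For the decision problems, put $\varepsilon=1/6$. For the full-output problems, let $\varepsilon$ be half the assumed constant success probability.

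Set $k=\lceil18r/\varepsilon\rceil$, and let $m$ be the largest power of two with $c_0km\le n$. Then $m=\Theta(n/r)=\Omega(\log^5n)$, whereas $\ell=O(\log^2n)$. So $(k,m)$ is admissible for large $n$.

The players build the graph of Lemma 11 without communication, pad it to $n$ vertices with isolated vertices, and run the given protocol. The cut weights are at most $m^{O(k)}\le n^{O(r)}$.

For the decision problems, the players obtain $q=1$ bit of the checksum. For the full-output problems they obtain $q=a$ bits, and $2^{-q}=1/m\le\varepsilon$ for large $n$. In both cases they succeed with probability at least $2^{-q}+\varepsilon$. Since $9r/k\le\varepsilon/2$, Theorem 4 gives
$$C\ge\frac{\varepsilon km^2}{256}=\Omega(n^2/r).\qquad\square$$

**Proof of Theorem 1.** Run a $p$-pass algorithm with $S$ bits of memory on the stream consisting of Alice's edges followed by Bob's. The players send the memory contents whenever control passes between them. This gives a protocol with $r=2p-1$ rounds and cost $rS$. By Theorem 2, $rS=\Omega(n^2/r)$, so $S=\Omega(n^2/p^2)$. $\square$

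**Proof of Corollary 3.** The lower bounds are Theorems 1 and 2. The upper bounds come from the standard blockwise simulation of the greedy scan.

For streaming, split the vertex order into $p$ blocks of size at most $\lceil n/p\rceil$. Keep an $n$-bit indicator of the vertices taken so far. In pass $i$, store the adjacency matrix of block $i$, and mark each of its vertices that has an already taken neighbor. This suffices to continue the scan through block $i$. The space is $O(n+n^2/p^2)$.

For communication, use $r$ blocks. Inductively, the sender of message $i$ knows the LFMIS on all blocks before block $i$. She sends:

- the LFMIS on block $i-1$, if $i>1$;
- the adjacency matrix of her edges inside block $i$;
- the set of vertices of block $i$ that her edges join to an already taken vertex.

The receiver can then continue the scan through block $i$. The total cost is $O(r\lceil n/r\rceil^2)=O(n^2/r)$. $\square$

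### An application to cut queries

Assadi, Chen and Khanna [1] also used graph cut functions to show that submodular minimization with $\rho$ rounds of adaptivity needs $\Omega(n^2/(\rho^5\log n))$ value queries. Much stronger adaptivity bounds are now known for general submodular functions [12]. For cut functions themselves, we obtain the following improvement of the bound in [1].

**Corollary 12.** *Let $1\le\rho\le n/\log^5n$. An algorithm that computes the weighted minimum $s$–$t$ cut value with constant probability, using $\rho$ rounds of cut queries, makes $\Omega(n^2/(\rho^2\log n))$ queries.*

*Proof.* Use the instances of Theorem 2 with $r=2\rho$. Their cut values have $O(\rho\log n)$ bits. The players simulate the algorithm with shared randomness. For each round of queries, Alice sends her contribution to every queried cut, and Bob replies with the totals. An algorithm with $Q$ queries thus gives a $2\rho$-round protocol of cost $O(Q\rho\log n)$. By Theorem 2, this cost is $\Omega(n^2/\rho)$. $\square$
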